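# Binary sequences with peak sidelobe level $O(\sqrt n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every large $n$ there is a $\pm1$ sequence of length $n$ whose nontrivial aperiodic autocorrelations are all at most $1.21\sqrt n$ in absolute value. The best previous bounds had order $\sqrt{n\log n}$, an order unchanged since 1968. The same sequences show that the least possible Mauduit–Sárközy correlation measure of order 2 is $\Theta(\sqrt n)$. Both results follow from a limit law for the peak sidelobe level of a random m-sequence.

## 1. Introduction

For $A=(a_0,\dots,a_{n-1})\in\{\pm1\}^n$ put
$$M(A)=\max_{0<u<n}\Big|\sum_{0\le i<n-u}a_ia_{i+u}\Big|,\qquad M^*(A)=\max_{0<u<n}\ \max_{0\le k\le l\le n-u}\Big|\sum_{k\le i<l}a_ia_{i+u}\Big|.$$
These are the *peak sidelobe level* and the Mauduit–Sárközy *correlation measure of order 2*. Let $\mu(n)\le\mu^*(n)$ be their minima over $\{\pm1\}^n$.

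### Previous results

Moon and Moser [MM] proved $\mu(n)=O(\sqrt{n\log n})$. Schmidt [S1] constructed sequences with $M\le\sqrt{2n\log 2n}$. The best bound I know is Mercer's [Me]:
$$\mu(n)\le\sqrt{2n(\log n-\log\log n+0.862)}.$$
Asymptotically this is no better than a random sequence, for which $M\sim\sqrt{2n\log n}$ (Schmidt [S2], following Alon, Litsyn and Shpunt [ALS]). The existence of an infinite family with $M=O(\sqrt n)$ is a long-standing conjecture; see [JY, Me].

The classical candidates are the m-sequences, defined below. Dmitriev and Jedwab [DJ] gave numerical evidence that almost all of them have $M$ of order $\sqrt n$. The proved bound was Sarwate's $O(\sqrt n\log n)$ [Sar].

For the correlation measure, the known bounds were
$$\sqrt{\tfrac12\lfloor n/3\rfloor}<\mu^*(n)\le(1+o(1))\sqrt{2n\log n},$$
due respectively to Alon, Kohayakawa, Mauduit, Moreira and Rödl [AKMMR] and to Schmidt [S3].

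The ultraflat Littlewood polynomials recently announced in [O] have autocorrelations of root mean square $o(\sqrt n)$. For the largest autocorrelation, that statement directly gives only $o(n)$.

### New results

**Theorem 1.** *For all sufficiently large $n$,*
$$\mu(n)\le\mu^*(n)\le1.21\sqrt n.$$
*If also $n=2^m-1$, the constant can be replaced by $0.854$. In particular, $\mu^*(n)=\Theta(\sqrt n)$.*

Throughout, $q=2^m$, $N=q-1$, $e(t)=e^{2\pi it}$, $\mathbb T=\mathbb R/\mathbb Z$, and $\psi(x)=(-1)^{\operatorname{Tr}x}$ on $\mathbb F_q$. The *m-sequences* of length $N$ are
$$A_{g,s}=\big(\psi(g^{s+k})\big)_{0\le k<N},$$
where $g\in\mathbb F_q$ is primitive and $s\in\mathbb Z/N\mathbb Z$. We choose $g$ uniformly at random among the $\varphi(N)$ primitive elements.

Let $X_1,X_3,X_5,\dots$ be independent and uniform on the unit circle. Extend them by $X_{2j}=X_j$ and $X_{-j}=\overline{X_j}$, and set
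$$W(t)=\sum_{j\ne0}\frac{X_j\,e(jt)}{2\pi ij},\qquad R=\operatorname{osc}W,$$
where $\operatorname{osc}f=\sup f-\inf f$. We will see that the dyadic partial sums of $W$ converge uniformly almost surely.

**Theorem 2.**

1. *$\mathbb E\max_sM^*(A_{g,s})^4=O(N^2)$.*
2. *For any choice of shifts $s=s(g)$, both $M(A_{g,s})/\sqrt N$ and $M^*(A_{g,s})/\sqrt N$ converge in law to $R$ as $m\to\infty$.*
3. *$R$ is not essentially bounded, and $\kappa=\operatorname{ess\,inf}R$ satisfies*
$$1/\sqrt2\le\kappa\le18/\sqrt{445}=0.8532\ldots$$

So the proportion of m-sequences with $M>\lambda\sqrt N$ is $O(\lambda^{-4})$, and almost all have $M>0.7\sqrt N$. This confirms the growth rate observed by Dmitriev and Jedwab. However, no fixed $\lambda$ works for all, or even almost all, m-sequences. We prove no lower bound for $\mu(n)$ itself.

**Deduction of Theorem 1.** We have $\mathbb P(R<0.854)>0$. Hence for all large $m$, a positive proportion of m-sequences have $M^*<0.854\sqrt N$. Given $n$, choose $m$ with $n\le N<2n$ and keep the first $n$ terms of such a sequence. Truncation does not increase $M^*$, and $0.854\sqrt2<1.21$. The lower bound on $\mu^*$ is that of [AKMMR]. ∎

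### Method

We use the idea of Sanders [San]. He lifts a near-perfect difference set from a cyclic group to the integers and expresses the lift through its Fourier coefficients, which are Gauss sums. After an extra averaging, Weil's bound shows that in moment calculations they can be replaced by independent random phases.

An m-sequence is the lift of a Singer difference set, and our extra average is over the generator $g$ defining the lift. We need a supremum rather than an $L^1$ norm, so the moment estimates must reach frequencies close to $\sqrt q$. They do so because the relevant curves have genus *linear* in their degree (§3). An elementary argument handles the higher frequencies (§4). Viewing partial exponential sums as a random path follows Kowalski and Sawin [KS].

Implied constants may depend on an arbitrarily small $\varepsilon>0$, and $m$ is assumed large.

## 2. Reduction to one walk

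For a character $\rho$ of $\mathbb F_q^\times$, let $G(\rho)=\sum_{x\ne0}\rho(x)\psi(x)$. Define $\chi$ by $\chi(g)=e(-1/N)$, so that $\chi$ is uniform among characters of order $N$. Put $\gamma_j=G(\chi^j)/\sqrt q$. Since $\psi$ is real and $\psi(x^2)=\psi(x)$, for $N\nmid j$ we have
$$|\gamma_j|=1,\qquad\gamma_{-j}=\overline{\gamma_j},\qquad\gamma_{2j}=\gamma_j.$$

If $t\in\mathbb F_q^\times$ has order $r$, then $\chi(t)$ is uniform on the primitive $r$th roots of unity. So $|\mathbb E\chi(t)|$ equals $1/\varphi(r)$ for squarefree $r$, and $0$ otherwise. By the divisor bound,
$$\sum_{t\in\mathbb F_q^\times}|\mathbb E\chi(t)|\ll q^\varepsilon.\tag{1}$$

Let $w:\mathbb T\to\mathbb R$ be the continuous function with integral zero that is linear on each $[k/N,(k+1)/N]$, with increment $(\psi(g^k)+1/N)/\sqrt q$ there. These increments sum to zero, and
$$\sum_{k\le i<l}\psi(g^i)=\sqrt q\,\big(w(l/N)-w(k/N)\big)-\frac{l-k}N.\tag{2}$$
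Computing the Fourier coefficients of $w'$ gives, for $0<|j|<N$,
$$\widehat w(j)=\frac{\gamma_j}{2\pi ij}\int_0^1e(-jt/N)\,dt=\frac{\gamma_j}{2\pi ij}+O(1/N).\tag{3}$$

Let $\omega$ be the modulus of continuity of $w$. The classical shift-and-add property, which also underlies [Sar, DJ], turns every autocorrelation into an increment of $w$.

**Lemma 3.** *There are numbers $\eta_m\to0$ such that, for all $g$ and $s$,*
$$\sqrt q\,\big(\operatorname{osc}w-2\omega(\eta_m)\big)-1\le M(A_{g,s})\le M^*(A_{g,s})\le\sqrt q\operatorname{osc}w+1.$$

*Proof.* For $0<u<N$ define $z(u)$ by $1+g^u=g^{z(u)}$. Then $\psi(g^i)\psi(g^{i+u})=\psi(g^{i+z(u)})$, so (2) gives the upper bound. It also shows that the autocorrelation at shift $u$ is within $1$ of
$$\sqrt q\left(w\Big(\frac{s+z(u)-u}N\Big)-w\Big(\frac{s+z(u)}N\Big)\right).$$

Consider the points $\big(z(u)/N,(z(u)-u)/N\big)\in\mathbb T^2$. Their Weyl sum at frequency $-(h_1,h_2)$ is the Jacobi sum
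$$\sum_{x\ne0,1}\chi^{h_1+h_2}(1+x)\,\chi^{-h_2}(x).$$
For fixed $(h_1,h_2)\ne(0,0)$ and large $m$, the two characters are not both trivial, so this has modulus at most $\sqrt q$. The points therefore equidistribute, uniformly in $g$.

It follows that these points, and all their translates, are $\eta_m$-dense in $\mathbb T^2$ for some $\eta_m\to0$. Choose $u$ so that the two arguments of $w$ above lie within $\eta_m$ of a maximum point and a minimum point. ∎

## 3. Correlations of four Gauss sums

**Lemma 4.** *Let $a,b,c,d$ be odd positive integers with $a+b=c+d=D$ and $\gcd(a,b,c,d)=1$. Suppose $abcd$ is not a square. For $t\in\mathbb F_q^\times$, let $n(t)$ count the pairs $x,y\in\mathbb F_q\setminus\{0,1\}$ with*
$$x^a(1+x)^b=t\,y^c(1+y)^d.$$
*Then $|n(t)-q-1|\le4D\sqrt q$.*

*Proof.* Over $\overline{\mathbb F}_2$, consider the projective curve defined by
$$F=x^a(x+z)^b+t\,y^c(y+z)^d.$$
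We show that it is irreducible, of geometric genus at most $(D-2)/2$.

*Affine singularities.* In the chart $z=1$, because the exponents are odd,
$$F_x=x^{a-1}(1+x)^{b-1},\qquad F_y=t\,y^{c-1}(1+y)^{d-1}.$$
So the affine singularities lie among the four points $P_{jk}=(j,k)$ with $j,k\in\{0,1\}$. All four lie on the curve.

Write $(\alpha_0,\alpha_1)=(a,b)$, $(\beta_0,\beta_1)=(c,d)$ and $r_{jk}=\gcd(\alpha_j,\beta_k)$. Fix $P_{jk}$ and drop the subscripts. Unit power series have roots of every odd order. Hence there are formal coordinates $u,v$, which are unit multiples of $x-j$ and $y-k$, in which
$$F=u^\alpha-v^\beta=\prod_{\zeta^r=1}\big(u^{\alpha/r}-\zeta v^{\beta/r}\big).$$
There are $r$ distinct branches. Each meets the line $x=j$ with multiplicity $\beta/r$, the line $y=k$ with multiplicity $\alpha/r$, and each other branch with multiplicity $\alpha\beta/r^2$. The delta invariant of the point is
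$$\frac r2\Big(\frac\alpha r-1\Big)\Big(\frac\beta r-1\Big)+\binom r2\frac{\alpha\beta}{r^2}=\frac{\alpha\beta-\alpha-\beta+r}2\ge\frac{(\alpha-1)(\beta-1)}2.\tag{4}$$

*Singularities at infinity.* On $z=0$ we have $F=x^D+ty^D$ and $F_z=x^{D-1}+ty^{D-1}$. These vanish together only if $t=1$, and then only at $(1:1:0)$. Put $x=1$ and $y=1+\sigma$ there. The coefficient of $\sigma z$ in $F$ is $d(D-1)$, which is odd. So the quadratic part of $F$ is not a square, and the point is an ordinary node.

In particular, there are finitely many singular points, so $F$ has no repeated factor.

*Irreducibility.* Suppose $F=F_1F_2$ with $\deg F_1=\lambda D$ and $0<\lambda<1$. Let $\lambda_{jk}$ be the proportion of the branches at $P_{jk}$ that belong to $F_1$.

The projective line $x=jz$ meets the curve only at $P_{j0}$ and $P_{j1}$, and similarly for $y=kz$. Bézout's theorem for $F_1$ and these four lines gives
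$$\sum_k\lambda_{jk}\beta_k=\lambda D\quad(j=0,1),\qquad\sum_j\lambda_{jk}\alpha_j=\lambda D\quad(k=0,1).$$
So the $2\times2$ matrix with entries $\alpha_j\beta_k(\lambda_{jk}-\lambda)$ has zero row and column sums. Its entries are therefore $(-1)^{j+k}\theta$ for some $\theta\in\mathbb Q$.

The curves $F_1$ and $F_2$ meet only at singular points of $F$. Bézout's theorem gives
$$\lambda(1-\lambda)D^2=\sum_{j,k}\alpha_j\beta_k\lambda_{jk}(1-\lambda_{jk})+\iota,$$
where $\iota\in\{0,1\}$ is the contribution of the possible node at infinity. Since $\sum\alpha_j\beta_k=D^2$ and $\sum\alpha_j\beta_k\lambda_{jk}=\lambda D^2$, this rearranges to
$$\iota=\sum_{j,k}\alpha_j\beta_k(\lambda_{jk}-\lambda)^2=\theta^2\sum_{j,k}\frac1{\alpha_j\beta_k}=\frac{\theta^2D^2}{abcd}.$$

If $\iota=1$, then $abcd$ is a square, contrary to hypothesis. If $\iota=0$, then every $\lambda_{jk}$ equals $\lambda$, so every $\lambda r_{jk}$ is an integer. The four numbers $r_{jk}$ have greatest common divisor $1$, so $\lambda$ is an integer. This is again a contradiction.

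*Counting points.* By (4), the geometric genus is at most
$$\frac{(D-1)(D-2)}2-\frac{(D-2)^2}2=\frac{D-2}2.$$
By Weil's theorem, the number of $\mathbb F_q$-points on the smooth model differs from $q+1$ by at most $(D-2)\sqrt q$. The points counted by $n(t)$ are nonsingular. All other rational points of the smooth model lie over $x\in\{0,1,\infty\}$, so there are at most $3D$ of them. ∎

**Lemma 5.** *Let $a,b,c,d$ be odd positive integers with $a+b=c+d=D<N$, and suppose $abcd$ is not a square. Then*
$$\big|\mathbb E\,\gamma_a\gamma_b\overline{\gamma_c\gamma_d}\big|\ll Dq^{-1/2+\varepsilon}.$$

*Proof.* Let $\ell=\gcd(a,b,c,d)$. Lemma 4 applies to $(a,b,c,d)/\ell$; let $n(t)$ be the corresponding count. We use the identity
$$\sum_{x\ne0,1}\chi^a(x)\chi^b(1+x)=\frac{G(\chi^a)G(\chi^b)}{G(\chi^D)}$$
and the conjugate of its analogue for $c,d$. Multiplying them gives
$$\gamma_a\gamma_b\overline{\gamma_c\gamma_d}=\frac1q\sum_{t\ne0}n(t)\chi(t^\ell)=\frac1q\sum_{t\ne0}\big(n(t)-q-1\big)\chi(t^\ell),$$
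since $\chi^\ell$ is nontrivial. Now $|n(t)-q-1|\le4(D/\ell)\sqrt q$, and the map $t\mapsto t^\ell$ is at most $\ell$-to-one. Take expectations and apply (1). ∎

## 4. Short sums

Put
$$\Delta(H)=\max_s\ \max_{0\le h\le H}\Big|\sum_{0\le k<h}\psi(g^{s+k})\Big|.$$

**Lemma 6.** $\big(\mathbb E\,\Delta(H)^4\big)^{1/4}\ll q^{1/3}+Hq^{-1/24+\varepsilon}$.

*Proof.* Let $L=\lfloor q^{1/3}\rfloor$ and $S=\{g^k:0\le k<L\}$. Let $r(z)$ count the pairs $(x,y)\in S^2$ with $x+y=z$, and put $\mathcal E=\sum_zr(z)^2$.

Then $\mathcal E$ counts the quadruples $0\le k_1,\dots,k_4<L$ with $g^{k_1}+\dots+g^{k_4}=0$. At most $3L^2$ quadruples consist of two equal pairs. Each other quadruple requires $g$ to be a root of a nonzero polynomial of degree less than $L$. Hence
$$\mathbb E\,\mathcal E\le3L^2+L^5/\varphi(N)\ll L^2q^\varepsilon.$$

For $b\ne0$ put $T(b)=\sum_{x,y\in S}\psi(bxy)$. We apply Cauchy–Schwarz twice, as in Konyagin's method for sums over subgroups:
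$$|T(b)|^2\le L\sum_zr(z)\sum_{x\in S}\psi(bxz),$$
$$|T(b)|^4\le L^4\sum_{z,z'}r(z)r(z')\psi(bzz')\le L^4\sqrt q\,\mathcal E.$$
The last step holds because the matrix $(\psi(bzz'))_{z,z'}$ has operator norm $\sqrt q$.

Shifting an interval of summation by $k_1+k_2$, where $0\le k_1,k_2<L$, changes a sum of signs by at most $4L$. Averaging over these shifts gives
$$\Big|\sum_{0\le k<h}\psi(g^{s+k})\Big|\le4L+L^{-2}\sum_{0\le k<h}|T(g^{s+k})|.$$
Thus $\Delta(H)\le4L+H(\sqrt q\,\mathcal E/L^4)^{1/4}$. The bound on $\mathbb E\,\mathcal E$ finishes the proof. ∎

## 5. Uniform approximation and the $O(\sqrt n)$ bound

From now on $I,J,K$ denote powers of two, including $1$. For a random function $f$, write $\mathcal N(f)=(\mathbb E\|f\|_\infty^4)^{1/4}$. Put
$$P_J(t)=\sum_{0<|j|<J}\frac{\gamma_j\,e(jt)}{2\pi ij}.$$
For any sequence $Z=(Z_j)$ indexed by the odd positive integers, put
$$B_I[Z](t)=\sum_{\substack{I\le j<2I\\ j\text{ odd}}}\frac{Z_j\,e(jt)}{2\pi ij}.$$
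The relation $\gamma_{2j}=\gamma_j$ gives, for $J\le K$,
$$P_K(t)-P_J(t)=2\operatorname{Re}\sum_{\substack{v\ge0,\ I\\ J\le2^vI<K}}2^{-v}B_I[\gamma](2^vt).\tag{5}$$
The polynomial $B_I[Z]^2$ has at most $2I$ terms. So Cauchy–Schwarz and Parseval give
$$\|B_I[Z]\|_\infty^4\le2I\int_{\mathbb T}|B_I[Z]|^4.\tag{6}$$

**Proposition 7.** *For $J\le q^{23/48}$, we have $\mathcal N(w-P_J)\ll J^{-1/5}+q^{-1/200}$.*

*Proof.* Let $K$ be the largest power of two not exceeding $q^{23/48}$.

*High frequencies.* The classical Dini–Lipschitz estimate [Z, Ch. II] says that $w$ differs uniformly from its Fourier partial sum over $|j|<K$ by $O(\omega(1/K)\log K)$. By (3), this partial sum is $P_K+O(K/N)$. By (2),
$$\omega(1/K)\ll\big(\Delta(N/K)+1\big)/\sqrt q.$$
Since $N/K\ll q^{25/48}$, Lemma 6 gives
$$\mathcal N(w-P_K)\ll q^{-1/48+\varepsilon}.\tag{7}$$

*The remaining frequencies.* For $I<K$,
$$\mathbb E\int_{\mathbb T}|B_I[\gamma]|^4=\frac1{(2\pi)^4}\sum_{a+b=c+d}\frac{\mathbb E\,\gamma_a\gamma_b\overline{\gamma_c\gamma_d}}{abcd},$$
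where $a,b,c,d$ are odd and lie in $[I,2I)$.

If $abcd=r^2$, then $r<4I^2$. By the divisor bound there are $O(I^{11/5})$ such quadruples, and we bound their terms trivially. Lemma 5 applies to the other $O(I^3)$ quadruples. With (6), this yields
$$\mathcal N(B_I[\gamma])^4\ll I^{-3}\big(I^{11/5}+I^4q^{-1/2+\varepsilon}\big)\ll I^{-4/5}+q^{-1/48+\varepsilon}.$$

Insert this in (5). Since $2^{-v}I^{-1/5}=2^{-4v/5}(2^vI)^{-1/5}$, we obtain
$$\mathcal N(P_K-P_J)\ll J^{-1/5}+q^{-1/192+\varepsilon}\log q.$$
Together with (7), this proves the proposition. ∎

As $P_1=0$, we have $\mathcal N(w)\ll1$. Lemma 3 now proves **Theorem 2(1)**. By truncation, this already gives $\mu^*(n)=O(\sqrt n)$ for all $n$.

## 6. The limit law

### The random model

Suppose the $Z_j$ are independent, with mean zero and $|Z_j|\le2$. Expanding the fourth power gives $\mathbb E|B_I[Z](t)|^4\ll I^{-2}$ for each $t$. So by (6),
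$$\mathcal N(B_I[Z])\ll I^{-1/4}.\tag{8}$$

Whenever $\sum_I\|B_I[Z]\|_\infty<\infty$, define $V[Z]=2\operatorname{Re}\sum_IB_I[Z]$. For bounded $f$, define
$$\mathcal Tf(t)=\sum_{v\ge0}2^{-v}f(2^vt),\qquad\text{so that}\quad\|\mathcal Tf\|_\infty\le2\|f\|_\infty.$$

Let $W_J$ be the partial sum of $W$ over $0<|j|<J$. By (8) and the analogue of (5), almost surely $V[X]$ is defined and $W_J$ converges uniformly to $W=\mathcal TV[X]$. Moreover,
$$\mathcal N(W-W_J)\ll J^{-1/4}.\tag{9}$$

### Low frequencies

We use the following case of a theorem of Rojas-León [RL, Theorem 1, in the quantitative form proved in §3]. An integer vector is called *primitive* if its coordinates are coprime and its first nonzero coordinate is positive.

> Fix distinct vectors $\mathbf a_1,\dots,\mathbf a_l\in\mathbb Z^r$, each an odd positive multiple of a primitive vector, and integers $c_1,\dots,c_l$, not all zero. For an $r$-tuple $\boldsymbol\rho$ of characters of $\mathbb F_q^\times$, write $\boldsymbol\rho^{\mathbf a}=\prod_k\rho_k^{a_k}$. Then the average of $\prod_i\big(G(\boldsymbol\rho^{\mathbf a_i})/\sqrt q\big)^{c_i}$, over the tuples with every $\boldsymbol\rho^{\mathbf a_i}$ nontrivial, is $O(q^{-1/2})$ as $q=2^m\to\infty$.

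The hypothesis in [RL] is that, in each primitive direction, the formal sums of characters $\sum_{\xi^j=1}\xi$ are linearly independent as $j$ ranges over the multipliers that occur. This holds for distinct odd $j$, since a character of order $j$ appears in no sum with a smaller index.

We must pass from all characters to those of order $N$.

**Lemma 8.** *For fixed $J$, the vector $(\gamma_j)_{0<j<J,\ j\text{ odd}}$ converges in law to $(X_j)_{0<j<J,\ j\text{ odd}}$.*

*Proof.* Fix integers $c_j$, not all zero, indexed by the odd $j$ with $0<j<J$. Put
$$\Lambda(\rho)=\prod_j\big(G(\rho^j)/\sqrt q\big)^{c_j}$$
if every such $\rho^j$ is nontrivial, and $\Lambda(\rho)=0$ otherwise. By Weyl's criterion it suffices to show that $\mathbb E\Lambda(\chi)\to0$.

Expand $\Lambda(\rho)=\sum_{t\ne0}\lambda_t\rho(t)$. By orthogonality,
$$\sum_t|\lambda_t|^4=N^{-3}\sum_{\rho_1,\rho_2,\rho_3}\Lambda(\rho_1)\Lambda(\rho_2)\overline{\Lambda(\rho_3)\Lambda(\rho_1\rho_2\rho_3^{-1})}.$$
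Apply the quoted theorem to the odd multiples of $(1,0,0)$, $(0,1,0)$, $(0,0,1)$ and $(1,1,-1)$ that occur here. It shows that the right side is $O_{J,c}(q^{-1/2})$.

Thus $\max_t|\lambda_t|\ll_{J,c}q^{-1/8}$. By (1), $\mathbb E\Lambda(\chi)\ll_{J,c}q^{-1/8+\varepsilon}$. ∎

**Proof of Theorem 2(2).** By Lemma 8, $\operatorname{osc}P_J\to\operatorname{osc}W_J$ in law for each fixed $J$. The functional $\operatorname{osc}$ is $2$-Lipschitz in the supremum norm. Letting $m\to\infty$ and then $J\to\infty$, Proposition 7 and (9) show that $\operatorname{osc}w\to R$ in law.

Since $\|P_J'\|_\infty\le2J$, we also have
$$\omega(\eta_m)\le2\|w-P_J\|_\infty+2J\eta_m.$$
Taking limits in the same order gives $\mathbb E\,\omega(\eta_m)\to0$. Lemma 3 completes the proof. ∎

## 7. Proof of Theorem 2(3)

Write $V=V[X]$. Since $W=\mathcal TV$ and $V(t+\frac12)=-V(t)$,
$$V(t)=W(t)-\tfrac12W(2t),\qquad W(t)+W(t+\tfrac12)=W(2t).\tag{10}$$
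Also $\int W=0$ and $\int W^2=\sum_{j\ne0}(2\pi j)^{-2}=1/12$.

### Unboundedness

Fix a large $J$. With positive probability, the $X_j$ with $j$ odd and $0<j<J$ are all so close to $i$ that they contribute $\gg\log J$ to $V(0)$. Independently, by (8), the remaining blocks contribute $O(1)$ with probability at least $1/2$. So $\|V\|_\infty$ is not essentially bounded. By (10), $\|V\|_\infty\le\frac32R$, so neither is $R$.

### The lower bound

Let the range of $W$ be $[-\alpha,\beta]$. Consider the convex function
$$\tfrac12\big(x^2+y^2+(x+y)^2\big)-(\beta-\alpha)(x+y)$$
on the hexagon $\{x,\,y,\,x+y\in[-\alpha,\beta]\}$. The vertices are $(\beta,0)$, $(-\alpha,0)$, $(\beta,-\alpha)$ and their reflections in $x=y$. The function equals $\alpha\beta$ at each vertex, so it is at most $\alpha\beta$ throughout.

Substitute $x=W(t)$ and $y=W(t+\frac12)$, use (10), and integrate. This gives $1/8\le\alpha\beta\le R^2/4$, so $R\ge1/\sqrt2$.

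### The upper bound

**Step 1: the support.** Call a deterministic sequence $Y$ *admissible* if all $|Y_j|=1$ and $\sum_I\|B_I[Y]\|_\infty<\infty$. We claim that then
$$\kappa\le\operatorname{osc}\mathcal TV[Y].\tag{11}$$
Given $\delta>0$, choose $J$ so that the blocks with $I\ge J$ contribute at most $\delta$ in supremum norm to $V[Y]$. By (8), we can arrange that the same holds for $V[X]$ with probability at least $1/2$.

Independently, the contributions of the finitely many earlier blocks to $V[X]$ and $V[Y]$ differ by at most $\delta$ with positive probability. So $\|W-\mathcal TV[Y]\|_\infty\le6\delta$ with positive probability, which proves (11).

**Step 2: a discontinuous profile.** Let $f$ take the value $f_r$ on $[r/8,(r+1)/8)$, where
$$(f_0,\dots,f_7)=(17,\,13,\,31,\,19,\,-17,\,-13,\,-31,\,-19).$$
Put $U=f/(4\sqrt{445})$. Its even Fourier coefficients vanish. For odd $j$, summing over the jumps gives $\widehat U(j)=x_j/(2\pi ij)$, where
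$$x_j=\frac{18-2\zeta+9\zeta^2-6\zeta^3}{\sqrt{445}},\qquad\zeta=e(-j/8).$$
As $\zeta^4=-1$, the numerator has squared modulus
$$445+(-36-18-54+108)(\zeta+\bar\zeta)=445.$$
Thus $|x_j|=1$.

To bound $\mathcal Tf$, set
$$Q_0=[13,34],\quad Q_1=[0,34],\quad Q_2=[-13,4],\quad Q_3=[-38,-29].$$
The following table shows that $f_r+\frac12Q_{r\bmod4}\subseteq Q_{\lfloor r/2\rfloor}$.

| $r$ | $f_r+\frac12Q_{r\bmod4}$ | contained in |
|---|---|---|
| 0, 1 | $[23.5,34]$, $[13,30]$ | $Q_0$ |
| 2, 3 | $[24.5,33]$, $[0,4.5]$ | $Q_1$ |
| 4, 5 | $[-10.5,0]$, $[-13,4]$ | $Q_2$ |
| 6, 7 | $[-37.5,-29]$, $[-38,-33.5]$ | $Q_3$ |

So the contraction $h\mapsto f+\frac12h(2\,\cdot)$ preserves the closed set of functions that map $[k/4,(k+1)/4)$ into $Q_k$ for each $k$. Its fixed point $\mathcal Tf$ therefore takes values in $[-38,34]$. Hence
$$\operatorname{osc}\mathcal TU\le\frac{72}{4\sqrt{445}}=\frac{18}{\sqrt{445}}.$$

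**Step 3: smoothing.** For $0<p<1$, let $\nu_p$ be the law on $\mathbb T$ of a number whose binary digits are independent and equal to $1$ with probability $p$.

The measure $\nu_p$ has no atoms, so $\nu_p*U$ is continuous. It is invariant under doubling, so $\mathcal T(\nu_p*U)=\nu_p*\mathcal TU$. Finally, $\widehat{\nu_p}(j)\to1$ for each $j$ as $p\to0$.

Let $U_p$ be a Fejér mean of $\nu_p*U$, of order at least $1/p$, with $\|U_p-\nu_p*U\|_\infty\le p$. Convolution with a probability measure does not increase oscillation, so
$$\operatorname{osc}\mathcal TU_p\le18/\sqrt{445}+4p.\tag{12}$$
Moreover, $U_p=V[y]$ for a finitely supported sequence $y=y(p)$ with $|y_j|\le1$. For each fixed odd $j$, we have $|y_j|\to1$ as $p\to0$.

**Step 4: restoring unit modulus.** Take independent random variables $Y_j$ on the unit circle with $\mathbb EY_j=y_j$, and put $Z=Y-y$. For each $j$,
$$\mathbb E|Z_j|^2=1-|y_j|^2\to0\qquad(p\to0).$$
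So $\mathbb E\|B_I[Z]\|_\infty\to0$ for each $I$. By (8) and dominated convergence, $\mathbb E\sum_I\|B_I[Z]\|_\infty\to0$.

There are therefore admissible realisations $Y=Y(p)$ with $\|V[Y]-U_p\|_\infty\to0$. Letting $p\to0$ in (11) and (12) gives $\kappa\le18/\sqrt{445}$. This completes the proofs of Theorems 2 and 1. ∎
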